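\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Alg}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\Toe}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
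\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}
\newcommand{\lin}{\ell_{\mathrm{in}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}

\title{The Least Spectral Dimension of a Nuclear C*-Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which separable unital nuclear C*-algebras carry a finitely summable spectral triple, assuming that their ideals satisfy the UCT, and we compute the least spectral dimension. It is always an integer and it is attained by a spectral metric space. It counts the extensions needed to assemble a separating family of irreducible representations from quasidiagonal pieces. In particular, a prime algebra in this class is finitely summable if and only if it is an iterated extension of quasidiagonal algebras, if and only if it embeds into a tensor power of the Toeplitz algebra with quasidiagonal coefficients. For the quantum $m$-sphere the least dimension is $\lfloor m/2\rfloor$.
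\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background.}
In noncommutative geometry a space is finite dimensional when its C$^*$-algebra carries a finitely summable spectral triple. The problem of deciding which algebras do so goes back to Connes \cite{Con}. He showed that such a triple produces a hypertrace, which excludes the Cuntz algebras and the reduced C$^*$-algebras of non-amenable groups. Voiculescu \cite{Voi2} then related the problem to quasicentral approximate units and to the growth of filtrations. Following Rieffel \cite{Ri}, one would also like the distance defined by the triple to induce the weak-$*$-topology on states. The triple is then called a \emph{spectral metric space}.

Existence results have been obtained for one class of algebras at a time. Christensen and Ivan found spectral metric spaces of arbitrarily small dimension on AF algebras and on commutative algebras \cite{CI1,CI2}. Skalski and Zacharias \cite{SZ} constructed spectral triples, without a summability bound, on all quasidiagonal algebras, and observed that quasidiagonality is not necessary. For recent work on crossed products see \cite{DGL}.

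Closest to this paper is the work of Hawkins and Zacharias \cite{HZ}, which builds on \cite{CI3}. They combine spectral metric spaces on $A$ and $B$ into one on an extension of $A$ by $\K\otimes B$, and the dimensions add. The extension must be of Toeplitz type, and its defining projection must be compatible with the Dirac operator of $A$. They ask whether more general extensions can be treated \cite[Question 7.2]{HZ}. Their wider aim is a general method for producing spectral metric spaces with good summability.

We show that for nuclear algebras extensions do provide such a method and that, under a UCT hypothesis, they account for every algebra with a finitely summable spectral triple. Quasidiagonal pieces contribute nothing to the least dimension, and each extension that cannot be avoided contributes exactly one.

\subsection{Outline of the paper.}
Hilbert spaces are separable, and so are C$^*$-algebras other than the obvious exceptions such as $B(H)$, products and ultraproducts. Ideals are closed and two-sided. We write $\K$ for the compact operators and $\Toe$ for the Toeplitz algebra. For a unital C$^*$-algebra $A$ put
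\[
s(A)=\inf\{s_0(D):(\Alg,H,D)\text{ is a spectral triple on }A\}\in[0,\infty],
\]
where $s_0$ denotes spectral dimension. As in \cite{HZ}, the representation in a spectral triple is required to be faithful.

\begin{definition}
Let $A$ be nuclear. Let $A^{(1)}$ be the smallest ideal of $A$ with quasidiagonal quotient, and set $A^{(0)}=A$ and $A^{(i+1)}=(A^{(i)})^{(1)}$.
\begin{enumerate}
\item The \emph{length} $\ell(A)$ is the least $n\ge0$ with $A^{(n+1)}=0$.
\item The \emph{length} $\ell(\sigma)$ of an irreducible representation $\sigma$ is the least $n\geq 0$ such that $\sigma(A)^{(n)}$ is a quasidiagonal set of operators.
\item The \emph{inner length} $\lin(A)$ is the least $n$ such that the irreducible representations of length at most $n$ separate the points of $A$.
\end{enumerate}
In each case the value is $\infty$ if there is no such $n$.
\end{definition}

Thus $\ell(A)\le n$ means that $A$ is obtained from quasidiagonal algebras by $n$ extensions. By \cite{BK2}, $\lin(A)=0$ means that $A$ is inner quasidiagonal. Our first result is the construction, which needs no UCT.

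\begin{customthm}{\ref{existence}}
Let $A$ be unital and nuclear with $\lin(A)\le n$. Then $A$ carries a spectral metric space of spectral dimension at most $n$.
\end{customthm}

The second is an obstruction which refines the tracial obstruction of Connes.

\begin{customthm}{\ref{series}}
Let $A$ be a unital C$^*$-algebra with a spectral triple of spectral dimension less than $n+1$. Then there are ideals $A=J_0\supseteq\dots\supseteq J_{n+1}=0$ such that each $J_i/J_{i+1}$ is stably finite. If $A$ is nuclear and its ideals satisfy the UCT, then each $J_i/J_{i+1}$ is quasidiagonal.
\end{customthm}

Localising this obstruction to irreducible representations, we find that it matches the construction.

\begin{customthm}{\ref{main}}
Let $A$ be a unital nuclear C$^*$-algebra all of whose ideals satisfy the UCT. Then
\[
s(A)=\lin(A)\in\{0,1,2,\dots,\infty\}.
\]
If this number is finite, it is the spectral dimension of a spectral metric space on $A$.
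\end{customthm}

The hypothesis holds for every type I algebra. For prime algebras the answer takes a simpler form.

\begin{customthm}{\ref{prime}}
Let $A$ be a unital prime nuclear C$^*$-algebra all of whose ideals satisfy the UCT. The following are equivalent.
\begin{enumerate}
\item $A$ has a finitely summable spectral triple.
\item $A$ carries a finitely summable spectral metric space.
\item $A$ has a finite composition series with quasidiagonal subquotients.
\item $A$ embeds into $\Toe^{\otimes n}\otimes B$ for some $n$ and some quasidiagonal $B$.
\end{enumerate}
The least $n$ in \textup{(4)} is $\ell(A)$, and $\ell(A)\le s(A)\le\ell(A)+1$. If $A$ has no ideal isomorphic to $\K$, then $s(A)=\ell(A)$.
\end{customthm}

Section \ref{review} collects preliminaries. In Section \ref{ext} we use Bott periodicity to bring every extension of nuclear algebras into a generalised Toeplitz form. This gives operators of polynomial growth close to those of a given irreducible representation, but they need not belong to the algebra. Section \ref{const} moves them into the algebra without losing control of the growth at any scale. Section \ref{metcon} deals with the metric condition and Section \ref{converse} with the lower bound. Section \ref{eg} treats quantum spheres of all dimensions and the permanence problem for extensions.

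These results concern the C$^*$-algebra alone. The smooth subalgebra is produced by the construction and cannot be prescribed. Our Dirac operators are bounded below, so they carry no K-homology. The lower bound, on the other hand, applies to every spectral triple.

\section{A review of spectral triples and quasidiagonality}\label{review}

\subsection{Spectral triples.}
A \emph{spectral triple} $(\Alg,H,D)$ on a unital C$^*$-algebra $A$ consists of a faithful unital representation on $H$, a self-adjoint operator $D$ with compact resolvent, and a dense $*$-subalgebra $\Alg$ whose elements preserve the domain of $D$ and have bounded commutator with $D$. Its \emph{spectral dimension} is
\[
s_0(D)=\inf\{p>0:\Tr(1+D^2)^{-p/2}<\infty\}=\limsup_{t\to\infty}\frac{\log\rank\chi_{[-t,t]}(D)}{\log t},
\]
and it is \emph{finitely summable} if $s_0(D)<\infty$. By \cite[Theorem 1.8]{Ri}, it is a spectral metric space if and only if $\{a\in\Alg:\|[D,a]\|\le1\}$ has totally bounded image in $A/\C1$.

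If $f'\in C_c^\infty(\R)$, $w>0$ and $X$ is self-adjoint, the Fourier transform gives the standard estimate
\begin{equation}\label{comm}
\|[f(X/w),y]\|\le c_f\,w^{-1}\|[X,y]\|.
\end{equation}
We also use the device of shifting direct summands, as in \cite{CI2}.

\begin{lemma}\label{shift}
Let $D_1,D_2,\dots$ be bounded below, with compact resolvent and $s_0(D_j)\le n$. There are constants $c_j$ such that $\bigoplus_j(D_j+c_j)$ is positive, has compact resolvent and has spectral dimension at most $n$.
\end{lemma}
\begin{proof}
By dominated convergence we can arrange that $D_j+c_j\ge1$ and $\Tr(D_j+c_j)^{-n-1/j}\le2^{-j}$.
\end{proof}

\subsection{Quasidiagonality.}
We refer to \cite[Chapter 7]{BO}. A set $\Omega\subseteq B(H)$ is a \emph{quasidiagonal set of operators} if, given finitely many elements of $\Omega$, finitely many vectors and $\eps>0$, there is a finite rank projection which commutes with the former and fixes the latter up to $\eps$. Then $C^*(\Omega)+\K+\C1$ is also such a set, and it is a quasidiagonal C$^*$-algebra. Conversely, a unital quasidiagonal C$^*$-algebra $B\subseteq B(H)$ with $B\cap\K=0$ is a quasidiagonal set of operators.

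Quasidiagonal algebras are stably finite. They are closed under subalgebras, products, unitisations and minimal tensor products; in particular the ideal $A^{(1)}$ exists. By the Choi--Effros lifting theorem, a nuclear subalgebra of $\prod B_k/\bigoplus B_k$, or of an ultraproduct of the $B_k$, is quasidiagonal if all $B_k$ are.

We use \emph{Voiculescu's theorem} \cite{Voi1} in the following form. If $B\subseteq B(H)$ is unital and $\rho$ is a unital representation vanishing on $B\cap\K$, there are unitaries $U_l$ such that, for each $b\in B$, the operators $U_lbU_l^*-(b\oplus\rho(b))$ are compact and tend to zero in norm.

\begin{lemma}\label{derived}
Let all algebras below be nuclear.
\begin{enumerate}
\item A $*$-homomorphism $B\to C$ maps $B^{(i)}$ into $C^{(i)}$.
\item If $B=J_0\supseteq J_1\supseteq\cdots$ are ideals with quasidiagonal subquotients, then $B^{(i)}\subseteq J_i$.
\item If $B=\varinjlim B_k$, with arbitrary connecting maps, then $B^{(i)}=\varinjlim B_k^{(i)}$.
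\item For an irreducible representation $\sigma$ of a unital algebra $A$ we have $\ell(\sigma(A))\le\ell(\sigma)\le\ell(\sigma(A))+1$, with equality on the left if $\sigma(A)\cap\K=0$. Moreover $\ell(A)\le\lin(A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The preimage of $C^{(1)}$ has quasidiagonal quotient. This gives (1) for $i=1$, and (1) and (2) follow by induction. In (3), the ideal $I=\varinjlim B_k^{(1)}$ lies in $B^{(1)}$ by (1). The quotient $B/I$ is a nuclear inductive limit of the quasidiagonal algebras $C_k=B_k/B_k^{(1)}$. It embeds in $\prod C_k/\bigoplus C_k$, so it is quasidiagonal. Thus $I=B^{(1)}$, and we iterate. Part (4) follows from (1) and the facts recalled above.
\end{proof}

The next lemma is needed when the two lengths in (4) differ.

\begin{lemma}\label{modK}
If $\K\subseteq J\subseteq B(H)$ and $J$ is a nuclear quasidiagonal C$^*$-algebra, then $J/\K$ is quasidiagonal.
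\end{lemma}
\begin{proof}
We may assume that $1\in J$ and $\dim H=\infty$. Let $q\colon J\to J/\K$ be the quotient map, $\gamma$ a unital completely positive section, and $\rho$ a Stinespring dilation of $\gamma$ on $H'\supseteq H$. For $a\in J$ the operator $\rho(q(a))|_H-a\colon H\to H'$ is compact. Fix a finite self-adjoint set $F\subseteq J$ and $\eps>0$. Let $e\neq0$ be any finite rank projection so large that $\|(\rho(q(a))|_H-a)(1-e)\|<\eps$ for $a\in F$.

The set $J\otimes1\subseteq B(H\otimes\ell^2)$ is quasidiagonal. So there is a finite rank projection $P_0$ which commutes with $F\otimes1$ up to $\eps$ and, after a small perturbation, commutes exactly with the finite dimensional algebra $e\K e\otimes1$. We can also require $P_0(e\otimes1)\ne0$. Then $P_0(e\otimes1)=e\otimes f$ for a projection $f$ of finite rank $r\ge1$. On $(H\otimes f\ell^2)\oplus(H'\otimes(1-f)\ell^2)$, which contains $H\otimes\ell^2$, put
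\[
\theta(a)=(a\otimes f)\oplus(\rho(q(a))\otimes(1-f)).
\]
Since $(e\otimes(1-f))P_0=0$, we have $\|(\theta(a)-a\otimes1)P_0\|<\eps$, and hence $\|[P_0,\theta(a)]\|<2\eps$, for $a\in F$. Also $\theta(e)\le P_0$. By Voiculescu's theorem $\theta$ is approximately unitarily equivalent to $a\mapsto a\otimes1_r$. So some projection $P\in\K\otimes M_r$ satisfies $\|[P,a\otimes1_r]\|<3\eps$ for $a\in F$ and $\|(1-P)(e\otimes1_r)\|<\eps$.

The maps $x\mapsto(1-P)(\gamma(x)\otimes1_r)(1-P)$ are completely positive and isometric, and take $J/\K$ into the quasidiagonal algebras $J\otimes M_r$. They become multiplicative as $F$ and $e$ increase and $\eps\to0$.
\end{proof}

\section{Extensions and their Toeplitz form}\label{ext}

\subsection{A consequence of Bott periodicity.}
Consider an extension of non-zero nuclear C$^*$-algebras
\[
0\longrightarrow J\longrightarrow E\overset{q}{\longrightarrow}Q\longrightarrow0 .
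\]
Fix a faithful representation $\psi\colon Q\to B(\ell^2)$ unitarily equivalent to $0\oplus\psi\oplus\psi\oplus\cdots$, where the zero summand is infinite dimensional. We recall three facts, valid for every coefficient algebra $B$. The representation $\psi\otimes1$ on the Hilbert module $\ell^2\otimes B$ is absorbing \cite{Kas}. Two absorbing extensions with the same class in $KK^1(Q,B)$ have Busby invariants conjugate by a multiplier unitary \cite[15.12]{Bla}. Every element of $KK(Q,B)$ is the class of a pair $(\phi,\psi\otimes1)$ of $*$-homomorphisms which agree modulo $\K\otimes B$ (\cite{Tho}; see also \cite[Section 2]{Sch2}).

\begin{proposition}\label{toeplitz}
There is a unitary $U\colon J\oplus(\ell^2\otimes J)\to\ell^2(\N_0)\otimes\ell^2\otimes J$ of Hilbert $J$-modules such that, for all $e\in E$,
\[
U\bigl(e\oplus(\psi(q(e))\otimes1)\bigr)U^*\in1\otimes\psi(q(e))\otimes1+\Toe\otimes\K\otimes J .
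\]
\end{proposition}
\begin{proof}
Let $x\in KK^1(Q,J)$ be the class of $E$. The class $t$ of the reduced Toeplitz extension $0\to\K\to\Toe_0\to C_0(\R)\to0$ is invertible. So $x$ is the Kasparov product of some $y\in KK(Q,C_0(\R)\otimes J)$ with $t\otimes1_J$. Write $\psi$ also for its amplifications, and represent $y$ by a pair $(\phi,\psi)$. Both maps take values in $C=C_0(\R)\otimes\K\otimes J+\psi(Q)$. In $KK(Q,C)$ we have $[\phi]-[\psi]=\iota_*y$, where $\iota$ is the inclusion of the ideal. Let $c$ be the class of
\[
0\longrightarrow\K\otimes\K\otimes J\longrightarrow\Toe_0\otimes\K\otimes J+\psi(Q)\longrightarrow C\longrightarrow0 .
\]
Then $\psi^*c=0$ and $\iota^*c=t\otimes1_J$, so $\phi^*c=x$. The Busby invariant of the pull-back along $\phi$ sends $a\in Q$ to the class of an element of $\psi(a)+\Toe_0\otimes\K\otimes J$. After replacing $(\phi,\psi)$ by $(\phi\oplus\psi,\psi\oplus\psi)$, this pull-back is absorbing. The extension defined by $e\mapsto e\oplus(\psi(q(e))\otimes1)$ is also absorbing with class $x$. We take $U$ to implement their equivalence.
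\end{proof}

\begin{corollary}\label{embed}
A nuclear C$^*$-algebra $A$ has $\ell(A)\le n$ if and only if it embeds into $\Toe^{\otimes n}\otimes B$ for a quasidiagonal $B$.
\end{corollary}
\begin{proof}
Suppose $\ell(A)\le n$ and argue by induction on $n$. We may assume $J=A^{(1)}\neq0$. Proposition \ref{toeplitz} embeds $A$ into $\Toe\otimes(\psi(A/J)+\K+\C1)\otimes\widetilde J$. The middle factor is quasidiagonal, and the unitisation $\widetilde J$ has length at most $n-1$.

Conversely, $\Toe^{\otimes n}\otimes B$ has a composition series whose subquotients are finite direct sums of the quasidiagonal algebras $\K^{\otimes i}\otimes C(\T^{n-i})\otimes B$, $0\le i\le n$. Intersect it with $A$.
\end{proof}

\subsection{Frames.}
We need a version of Corollary \ref{embed} inside a given representation. Let $N$ be self-adjoint with spectrum in $\N_0$. An operator $y$ has \emph{$N$-propagation} at most $r$ if $\chi_{\{u\}}(N)\,y\,\chi_{\{v\}}(N)=0$ whenever $|u-v|>r$. We abbreviate $\chi_r=\chi_{[0,r]}(N)$.

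\begin{definition}
An \emph{$n$-frame} on $H$ consists of such an operator $N$ and projections $P_i\uparrow1$ commuting with $N$, with
\[
\rank(P_i\chi_r)\le C_i(1+r)^n\qquad(r\ge0)
\]
for some constants $C_i$. Let $\cS_0$ be the $*$-algebra of bounded operators of finite $N$-propagation which commute with all but finitely many $P_i$. Let $\cS$ be its norm closure, and put $\cL=\{y\in\cS:\lim_r\|y-\chi_ry\chi_r\|=0\}$.
\end{definition}

The set $\cL$ is an ideal of $\cS$ containing $\K$. The rank condition and the algebras $\cS$ and $\cL$ do not change if we discard finitely many $P_i$. Nor do they change if $N$ is replaced by a bounded perturbation $N'$ with spectrum in $\N_0$ which commutes with the $P_i$. For the ranks this is the min-max principle. An element of $\cS_0$ has bounded commutator with $N'$, so it is the norm limit of its Fej\'er means for $\operatorname{Ad}e^{itN'}$, and these have finite $N'$-propagation. For $\cL$, note that $N'\chi_r$ is bounded.

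\begin{proposition}\label{frame}
Let $B\subseteq B(H)$ be unital and nuclear, with ideals $B=J_0\supseteq\dots\supseteq J_n\supseteq\K$. Suppose that $J_i/J_{i+1}$ is quasidiagonal for $i<n$ and that $J_n$ is a quasidiagonal set of operators. Then $H$ has an $n$-frame with $B\subseteq\cS$ and $J_n\subseteq\cL$.
\end{proposition}
\begin{proof}
For $n=0$ take $N=0$, and finite rank projections $P_i\uparrow1$ with $\sum_i\|[P_i,b]\|<\infty$ for a dense set of $b\in B$. Deleting the off-diagonal corners of $b$ with respect to all $P_i$, $i\ge j$, changes $b$ by at most $\sum_{i\ge j}\|[P_i,b]\|$. Hence $B\subseteq\cS=\cL$.

Let $n\ge1$ and $J=J_1$. By induction there is an $(n-1)$-frame $(N',P_i')$ on $H$ with $J+\C1\subseteq\cS$ and $J_n\subseteq\cL$. We may assume $Q=B/J\ne0$. The case $n=0$ gives a $0$-frame $(0,P_i'')$ for $\psi(Q)+\K+\C1$. With $N_\Toe$ the number operator on $\ell^2(\N_0)$, the operators
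\[
N=N_\Toe\otimes1\otimes1+1\otimes1\otimes N',\qquad P_i=1\otimes P_i''\otimes P_i'
\]
form an $n$-frame on $H_1=\ell^2(\N_0)\otimes\ell^2\otimes H$. Its algebra $\cS$ contains $\Toe\otimes(\psi(Q)+\K)\otimes(J+\C1)$, and its ideal $\cL$ contains $\K\otimes\K\otimes J_n$.

Induce the unitary of Proposition \ref{toeplitz} along the non-degenerate inclusion $J\subseteq B(H)$. We obtain a representation $\theta$ of $B$ on $H_1$ which is unitarily equivalent to $\id\oplus((\psi\circ q)\otimes1)$ and satisfies $\theta(B)\subseteq\cS$. A module unitary preserves the ideal of compact module operators corresponding to $J_n$. So $\theta(J_n)\subseteq\K\otimes\K\otimes J_n\subseteq\cL$.

We now remove the degenerate part of $\theta$. Approximate $\theta(1)$ by a self-adjoint element of $\cS_0$ and apply smooth functional calculus. This gives a nearby projection $p\in\cS$ which commutes with almost all $P_i$ and has bounded commutator with $N$. Conjugating $\theta$ by a unitary in $\cS$, we may assume $\theta(1)=p$. Discard finitely many $P_i$ and replace $N$ by the integer part of $pNp+(1-p)N(1-p)$. The frame now restricts to $pH_1$.

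On $pH_1$, the representation $\theta$ is the sum of $\id$ and a unital representation vanishing on $\K$. By Voiculescu's theorem it is unitarily equivalent to $\id$ modulo compact operators. As $\K\subseteq\cL$, transporting the frame to $H$ completes the proof.
\end{proof}

\begin{corollary}\label{family}
Let $A$ be unital and nuclear with $\lin(A)\le n$. There is a countable separating family of irreducible representations $\sigma_j\colon A\to B(H_j)$ with pairwise incomparable kernels, such that each $H_j$ has an $n$-frame with $\sigma_j(A)\subseteq\cS$ and $\sigma_j(A)\cap\cL\ne0$.
\end{corollary}
\begin{proof}
Let $\mathcal P$ be the set of kernels of irreducible representations of length at most $n$. Let $I$ be the intersection of a chain in $\mathcal P$ without least element. It is prime, hence the kernel of an irreducible representation $\sigma$, and $\ell(A/I)\le n$ by Lemma \ref{derived}. The algebra $\sigma(A)$ does not contain $\K$, since $\K$ would lie in each of its non-zero ideals. So $\ell(\sigma)\le n$ and $I\in\mathcal P$. By Zorn's lemma every element of $\mathcal P$ contains a minimal one. By separability, countably many minimal elements have zero intersection.

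It remains to find a frame for an irreducible $\sigma$ with $m=\ell(\sigma)\le n$. We apply Proposition \ref{frame} to $J_i=\sigma(A)^{(i)}+\K$, $0\le i\le m$. If $\sigma(A)\cap\K=0$, the hypotheses are clear, and $\sigma(A)^{(m)}\ne0$ by Lemma \ref{derived}(4). Otherwise $\K\subseteq\sigma(A)\cap\cL$, and $J_i=\sigma(A)^{(i)}$ whenever the latter is non-zero. The only possible exception is $\sigma(A)^{(m)}=0$. In that case $J_{m-1}$ is quasidiagonal, and so is $J_{m-1}/J_m=J_{m-1}/\K$ by Lemma \ref{modK}.
\end{proof}

\section{Construction of the spectral triple}\label{const}

Elements of $\cS_0$ have bounded commutator with suitable operators of dimension $n$. However, $\sigma(A)$ need not contain any non-scalar element of $\cS_0$. Following an idea of Blackadar and Kirchberg \cite{BK1}, we correct finite rank errors by Kadison's transitivity theorem. Each correction creates a new error elsewhere. The ideal $\cL$ lets us confine it to a region where $N$ is bounded, and there we can make it commute with the Dirac operator.

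\subsection{Correcting finite rank errors.}

\begin{lemma}\label{kadison}
Let $\sigma$ be an irreducible representation of $A$ on a space with an $n$-frame, and let $I$ be an ideal with $0\ne\sigma(I)\subseteq\cL$. Let $\kappa=\kappa^*$ be supported on $P_i\chi_r$ and let $\eta>0$. Then there are self-adjoint elements $g\in I$ and $G\in\cS_0$, and a number $r'$, such that
\[
\|g\|\le2\|\kappa\|,\qquad\|\sigma(g)-\kappa-G\|<\eta,\qquad P_iG=0,\qquad G=\chi_{r'}G\chi_{r'}.
\]
\end{lemma}
\begin{proof}
The restriction of $\sigma$ to $I$ is irreducible and $\kappa$ has finite rank. By Kadison transitivity there is a positive contraction $e\in I$ with $\sigma(e)\kappa=\kappa$. Choose $r'\ge r$ with $4\|\kappa\|\,\|\sigma(e)(1-\chi_{r'})\|<\eta$. By transitivity again, there is a self-adjoint $b\in I$ with $\|b\|\le2\|\kappa\|$ such that $\sigma(b)$ agrees with $\kappa$ on the finite dimensional space $\sigma(e)P_i\chi_{r'}H$.

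Put $g=ebe$. Then $\sigma(g)P_i\chi_{r'}=\kappa$. Therefore $x=\chi_{r'}(\sigma(g)-\kappa)\chi_{r'}\in\cS$ satisfies $xP_i=0$ and $\|\sigma(g)-\kappa-x\|<\eta$. Approximate $x$ by a self-adjoint element of $\cS_0$, and compress by $(1-P_i)\chi_{r'}$ to obtain $G$.
\end{proof}

\subsection{The Dirac operator.}

\begin{theorem}\label{triple}
Let $A$ be unital and nuclear with $\lin(A)\le n$. Then $A$ has a spectral triple $(\Alg,H,D)$ with $D\ge0$ and $s_0(D)\le n$.
\end{theorem}
\begin{proof}
Take $\sigma_j$ and the frames from Corollary \ref{family}. Let $(c_m)$ be a sequence of self-adjoint elements all of whose tails are dense in $A_{sa}$. Put $\eps_k=4^{-k}$.

\smallskip\noindent
\emph{Step 1: the induction.} At the start of stage $k$ we have self-adjoint elements $a_{m,k}\in A$ and $T_{j,m,k}\in\cS_0\subseteq B(H_j)$, for $j,m\le k$, with
\begin{equation}\label{model}
\|\sigma_j(a_{m,k})-T_{j,m,k}\|<\eps_k .
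\end{equation}
Here $a_{k,k}=c_k$, and for $\max(j,m)=k$ we choose $T_{j,m,k}$ freely subject to \eqref{model}. For each $j\le k$ we make the following choices. We mostly drop $j$ from the notation, and conditions involving stage $k-1$ are void when $k=j$.

(a) Choose self-adjoint $y_m\in\cS_0$, $m\le k$, with
\[
\|y_m\|<\eps_k,\qquad\|\sigma_j(a_{m,k})-T_{m,k}-y_m\|<\eps_{k+1}/2 .
\]
Let the integer $r_k\ge\max(1,r_{k-1})$ bound their $N$-propagation.

(b) Choose $i_k>i_{k-1}$ such that the $y_m$, and the operators $G_{m,k-1}$ from the previous stage, commute with $P_i$ for all $i\ge i_k$. Then choose an integer $\lambda_k>\lambda_{k-1}$ such that every $G_{m,k-1}$ is supported on $\chi_{\lambda_k}$ and
\begin{equation}\label{large}
\lambda_k^{1/k}\ge\max(r_k^2,C_{i_k}).
\end{equation}

(c) Put $Q_k=P_{i_k}\chi_{\lambda_k}$ and $Y_{m,k}=(1-Q_k)y_m(1-Q_k)$. The operator $\kappa=y_m-Y_{m,k}$ has norm at most $2\eps_k$ and is supported on $P_{i_k}\chi_{\lambda_k+r_k}$. Since $\ker\sigma_j$ is prime and the kernels are incomparable, $\sigma_j$ does not vanish on the ideal
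\[
I=\sigma_j^{-1}(\cL)\cap\bigcap_{l\le k,\ l\ne j}\ker\sigma_l .
\]
Apply Lemma \ref{kadison} with $i=i_k$ and $\eta=\eps_{k+1}/2$ to obtain $g_{j,m,k}$ and $G_{m,k}$.

Having done this for all $j\le k$, set
\[
a_{m,k+1}=a_{m,k}-\sum_{j\le k}g_{j,m,k},\qquad T_{m,k+1}=T_{m,k}+Y_{m,k}-G_{m,k}.
\]
Then \eqref{model} holds for $k+1$. As $\|a_{m,k+1}-a_{m,k}\|\le4k\eps_k$, the limits $a_m=\lim_ka_{m,k}$ exist and $\|a_m-c_m\|\to0$. So $(a_m)$ is dense in $A_{sa}$, and $\sigma_j(a_m)=\lim_kT_{j,m,k}$.

\smallskip\noindent
\emph{Step 2: the operator on $H_j$.} Fix $j$. For $k\ge j$ let $\Lambda$ act as $\lambda_k$ on the range of $P_{i_k}-P_{i_{k-1}}$, where $P_{i_{j-1}}=0$. Put $X=\max(N,\Lambda)$. Then
\[
\chi_{[0,t]}(X)=P_{i_k}\chi_t\qquad(\lambda_k\le t<\lambda_{k+1}),
\]
and this projection has rank at most $t^{1/k}(1+t)^n$ by \eqref{large}. Let $f$ be the continuous function with $f(0)=0$, slope $1$ on $[0,\lambda_j]$ and slope $r_k^{-2}$ on $[\lambda_k,\lambda_{k+1}]$. It is concave, and $f(t)\ge t/r_k^2\ge t^{1-1/k}$ on $[\lambda_k,\lambda_{k+1}]$. Hence $D_j=f(X)$ has compact resolvent and $s_0(D_j)\le n$.

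\smallskip\noindent
\emph{Step 3: commutators.} Suppose that $y$ has $N$-propagation at most $r$ and commutes with $P_i$ for $i\ge i_k$. Then $y$ commutes with $\max(\Lambda,\lambda_k)$, so it has propagation at most $r$ with respect to $\max(X,\lambda_k)$. In particular every element of $\cS_0$ has finite $X$-propagation, and so has bounded commutator with $D_j$.

Since $Q_k=\chi_{[0,\lambda_k]}(X)$, it also follows that $Y_{m,k}$ has $X$-propagation at most $r_k$ and is supported where $X>\lambda_k$. There $f$ has slope at most $r_k^{-2}$. Summing over the $2r_k+1$ diagonals of $Y_{m,k}$ gives
\[
\|[D_j,Y_{m,k}]\|\le(2r_k+1)\,r_k\,r_k^{-2}\,\eps_k\le3\eps_k .
\]
The operator $G_{m,k}$ commutes with every $P_{i_l}$, hence with $\Lambda$. It is supported on $(1-P_{i_k})\chi_{\lambda_{k+1}}$, where $X=\Lambda$. Thus $[D_j,G_{m,k}]=0$.

We conclude that $\sup_k\|[D_j,T_{m,k}]\|<\infty$. As $D_j$ is closed, $\sigma_j(a_m)$ preserves its domain and has bounded commutator with it.

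\smallskip\noindent
\emph{Step 4: the sum.} Multiply each $D_j$ by a positive constant so that $\|[D_j,\sigma_j(a_m)]\|\le1$ for $m\le j$. Then $\sup_j\|[D_j,\sigma_j(a_m)]\|<\infty$ for every $m$. Lemma \ref{shift} now gives $D$ on $\bigoplus_jH_j$, and we let $\Alg$ be the unital algebra generated by the $a_m$.
\end{proof}

\section{The metric condition}\label{metcon}

We obtain Rieffel's condition by summing many bounded perturbations of $D$. This does not increase the dimension, and nuclearity makes the resulting Lipschitz ball small.

\begin{theorem}\label{existence}
Let $A$ be unital and nuclear with $\lin(A)\le n$. Then $A$ carries a spectral metric space of spectral dimension at most $n$.
\end{theorem}
\begin{proof}
Start with the triple of Theorem \ref{triple} and its generators $a_m$. Passing to an infinite multiple by Lemma \ref{shift}, we may assume that $A\subseteq B(H)$ and $A\cap\K=0$. The elements $b_m=a_m/(m+m\|a_m\|)$ are self-adjoint contractions tending to zero. Put
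\[
\mathcal V=\{V=V^*\in B(H):\sup_m\|[V,b_m]\|\le1\},\qquad M(a)=\sup_{V\in\mathcal V}\|[V,a]\| .
\]
Choose a countable set $\mathcal V_0\subseteq\mathcal V$ which contains $0$ and is strongly dense in each ball of $\mathcal V$ of integer radius. The supremum defining $M$ may be taken over $\mathcal V_0$. By Lemma \ref{shift} there are constants $c_V$ such that
\[
D'=\bigoplus_{V\in\mathcal V_0}(D+V+c_V)
\]
has compact resolvent and $s_0(D')\le n$. Each $[D',a_m]$ is bounded, and $M(a)\le2\|[D',a]\|$. It therefore suffices to show that $\{a\in A:M(a)\le1\}$ is totally bounded modulo scalars.

Let $M(a)\le1$. Taking real and imaginary parts shows that, for $W\in B(H)$ and $\eps>0$,
\begin{equation}\label{transfer}
\sup_m\|[W,b_m]\|\le\eps\quad\Longrightarrow\quad\|[W,a]\|\le2\eps .
\end{equation}
In particular $\|[W,a]\|\le4$ for all unitaries $W$. So the numerical range of $a$ has diameter at most $4$, and $a$ is within $8$ of a scalar.

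Fix $\eps>0$. By nuclearity there are unital completely positive maps $\alpha\colon A\to M_d$ and $\beta\colon M_d\to A$ such that $\beta\alpha$ moves every $b_m$ and $b_m^2$ by at most $\eps^2$. Write $\beta\alpha=W^*\rho(\cdot)W$ with $\rho$ a unital representation and $W$ an isometry. Then
\[
\|\rho(b_m)W-Wb_m\|^2=\|\beta\alpha(b_m^2)-\beta\alpha(b_m)b_m-b_m\beta\alpha(b_m)+b_m^2\|\le3\eps^2 .
\]
Voiculescu's theorem gives isometries $U_l\colon H_\rho\to H$ with $\|U_l\rho(x)-xU_l\|\to0$ for all $x\in A$. The convergence is uniform on the null sequence $(b_m)$. So for large $l$ the isometry $W_l=U_lW$ satisfies $\sup_m\|[W_l,b_m]\|\le2\eps$, and $\|a-W_l^*aW_l\|\le4\eps$ by \eqref{transfer}. Letting $l\to\infty$ we get $\|a-\beta\alpha(a)\|\le4\eps$.

Thus the set in question is bounded modulo scalars and lies within $4\eps$ of the finite dimensional space $\beta(M_d)$. As $\eps$ is arbitrary, it is totally bounded modulo scalars.
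\end{proof}

The proof shows that the metric condition holds for the maximal Lipschitz algebra of $D'$, and not only for $\Alg$.

\section{From spectral triples to extensions}\label{converse}

A ball of radius $R$ in a $p$-dimensional space has a boundary of size about $R^{p-1}$. Compression to the ball is therefore multiplicative modulo operators of that rank. On the kernel of the resulting homomorphism the ball itself has size $R^{p-1}$, and the argument can be repeated. We now make this precise.

\subsection{The composition series.}
We use a quantitative form of the quasicentral approximate units in \cite{Voi2}.

\begin{definition}
A \emph{$p$-cutoff} for a unital C$^*$-algebra $A\subseteq B(H)$ consists of numbers $R_k\to\infty$ and positive contractions $T_k\to1$ (strongly), such that $\rank T_k\le R_k^p$ and the $*$-algebra
\[
\Alg_T=\{a\in A:\sup_kR_k\|[T_k,a]\|<\infty\}
\]
is dense in $A$.
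\end{definition}

By \eqref{comm}, $\Alg_T$ is closed under smooth functional calculus of self-adjoint elements. A spectral triple with $s_0(D)<p$ gives a $p$-cutoff $T_k=f(D/k)$, $R_k=k$, for large $k$, where $f\in C_c^\infty(-1,1)$ and $0\le f\le1=f(0)$. Cutoffs pass to subrepresentations by compression.

Fix a $p$-cutoff and a free ultrafilter $\omega$. The norm ultrapower $B(H)_\omega$ contains $A$, the element $T=(T_k)$, and the corner $\cM=\prod_\omega B(T_kH)$, which is an ultraproduct of matrix algebras. For $\alpha\in\R$ let $\cI_\alpha\subseteq B(H)_\omega$ be the closure of the set of classes of sequences with $\rank x_k=O(R_k^\alpha)$. This is an ideal, and it is zero if $\alpha<0$. Write $\rk_\eps(x)$ for the number of singular values of $x$ greater than $\eps$. If a sequence $(x_k)$ of finite rank operators lies in $\cI_\alpha$, then for each $\eps>0$ there is $C$ with $\rk_\eps(x_k)\le CR_k^\alpha$ for $\omega$-almost all $k$.

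\begin{lemma}\label{slab}
Let $J$ be an ideal of $A$ with $TJ\subseteq\cI_\alpha$, and let $\beta>\alpha-1$. There is a positive contraction $h\in\cM$ commuting with $A$ such that $Th=T$ and $(h-h^2)J\subseteq\cI_\beta$.
\end{lemma}
\begin{proof}
Fix $0<\delta<1/2$ with $\alpha-1+3\delta\le\beta$, and put $w_k=R_k^{\delta-1}$. Let $b\in J$ be a strictly positive contraction. Let $\varphi\ge0$ be a Schwartz function of integral one whose Fourier transform is supported in $(-1,1)$, and put
\[
b_k=\int e^{isT_k/w_k}\,b^2\,e^{-isT_k/w_k}\,\varphi(s)\,ds .
\]
These averages are contractive and move a fixed element of $\Alg_T$ by $O(R_k^{-\delta})$. So $\|b_k-b^2\|\to0$. Moreover $Eb_kE'=0$ if $E,E'$ are spectral projections of $T_k$ for sets at distance at least $w_k$.

Since $bT\in\cI_\alpha$, there are numbers $\eps_k$ with $\lim_\omega\eps_k=0$ and
\[
\rk_{\eps_k^2}(bT_k)\le R_k^{\alpha+\delta}.
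\]
Enlarging them, we may assume that $\eps_k\ge R_k^{-\delta}$ and $\|b_k-b^2\|\le\eps_k^2$. For large $k$, the interval $[\eps_k,2\eps_k]$ contains at least $R_k^{1-2\delta}/3$ closed intervals of length $w_k$ at mutual distance at least $w_k$. Let $E_i$ be the corresponding spectral projections of $T_k$, and $E$ their sum. As $T_k\ge\eps_k$ on the range of $E$, we have $\rk_{\eps_k}(bE)\le R_k^{\alpha+\delta}$. Comparing with $b_k$ gives
\[
\Bigl\|Eb^2E-\sum_iE_ib^2E_i\Bigr\|\le2\eps_k^2 .
\]
So $\sum_iE_ib^2E_i$ has at most $R_k^{\alpha+\delta}$ eigenvalues greater than $3\eps_k^2$. For one of the intervals, say $[t_k,t_k+w_k]$, the projection $E_i$ therefore satisfies
\[
\rk_{2\eps_k}(bE_i)\le3R_k^{\alpha-1+3\delta}.
\]
Let $f\colon\R\to[0,1]$ be smooth, zero on $(-\infty,0]$ and one on $[1,\infty)$. Put $h_k=f((T_k-t_k)/w_k)$. Then $h=(h_k)\in\cM$, and $h$ commutes with $A$ by \eqref{comm}. We have $\|T_k(1-h_k)\|\le2\eps_k$. Finally $h_k-h_k^2$ is supported on $E_i$, so $(h-h^2)b\in\cI_\beta$. This suffices because $bJ$ is dense in $J$.
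\end{proof}

\begin{proposition}\label{chain}
Let $A$ have a $p$-cutoff with $p<n+1$. Then there are ideals $A=J_0\supseteq\dots\supseteq J_{n+1}=0$ such that each $J_i/J_{i+1}$ embeds into a quotient of $\cM$, and $TJ_n\subseteq\cI_\alpha$ for some $\alpha<1$.
\end{proposition}
\begin{proof}
Put $\alpha_i=p-i\theta$, where $p/(n+1)<\theta<1$. Then $\alpha_{n+1}<0$ and $\alpha_n<1$. We construct the ideals with $TJ_i\subseteq\cI_{\alpha_i}$, which holds for $J_0=A$. Given $J_i$, take $h$ from Lemma \ref{slab} with $\beta=\alpha_{i+1}$. The map $a\mapsto ha=h^{1/2}ah^{1/2}$ induces a $*$-homomorphism $J_i\to\cM/(\cM\cap\cI_\beta)$. Let $J_{i+1}$ be its kernel. For $a\in J_{i+1}$ we have $Ta=Tha\in\cI_\beta$, as required. At the last step $TJ_{n+1}=0$, so $J_{n+1}=0$ because $T_k\to1$ strongly.
\end{proof}

\subsection{Quasidiagonality of the subquotients.}
For the trace kernel ideal the next result is the theorem of Tikuisis, White and Winter \cite{TWW}. We adapt Schafhauser's proof of it \cite{Sch1} to an arbitrary ideal. This is the only place where the UCT of \cite{RS} is used.

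\begin{proposition}\label{tww}
Let $\cM$ be a norm ultraproduct of matrix algebras and $\cI$ an ideal of $\cM$. Every separable nuclear subalgebra $Q\subseteq\cM/\cI$ satisfying the UCT is quasidiagonal.
\end{proposition}
\begin{proof}
We may assume $0\ne\cI\ne\cM$. Let $\cU$ be the ultrapower of the universal UHF algebra. It has real rank zero and its corners have trivial $K_1$. Its projections are compared by their sequences of traces, which lie in the totally ordered divisible group $\mathbb Q^\omega$. Embed $\cM$ coordinatewise in $\cU$ with unit of trace $1/2$, and let $\cJ$ be the ideal generated by $\cI$. A projection in $\cJ\cap\cM$ is dominated by a finite multiple of a projection in $\cI$, so $\cJ\cap\cM=\cI$. Hence $Q\subseteq\cU/\cJ$, and $Q$ does not contain the unit of $\cU/\cJ$. We note two properties.
\begin{enumerate}
\item[(a)] $\cJ$ has real rank zero, $K_1(\cJ)=0$, and $K_0(\cJ)$ is divisible and injects into $K_0(\cU)$.
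\item[(b)] If $p\in\cJ$ is a projection and $0\le y\notin\cJ$, then $p=z^*yz$ for some $z\in\cJ$.
\end{enumerate}
For (b), the hereditary subalgebra generated by $y$ contains a projection outside $\cJ$. This projection dominates $p$ because the order is total.

Choose a separable subalgebra $E\subseteq\cU$ with image $Q$ and with $B=E\cap\cJ\ne0$. Adjoining countably many elements of $\cJ$ countably many times, as in \cite[II.8.5]{Bla2}, we arrange that (a) holds for $B$ and that (b) holds for $B\subseteq\widetilde E=E+\C1$. For (b) it is enough to adjoin witnesses for $p$ and $(y-\eps)_+$, with $p$ and $y$ in countable dense sets and $\eps$ rational.

Let $x\in\widetilde E\setminus B$. By (b), every projection of $B$ is equivalent to one in $\overline{xBx^*}$. Replacing $x$ by $(1-p')x$, we can choose it orthogonal to any given projection $p'\in\overline{xBx^*}$. For $x=1$ this shows that $B$ is stable \cite{HjR}. In general, $\overline{xBx^*}$ contains an orthogonal family with infinitely many copies of each member of an approximate unit of projections of $B$. This family generates a stable hereditary subalgebra which is full in $B$. So the unitisation of
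\[
0\longrightarrow B\longrightarrow E\longrightarrow Q\longrightarrow0
\]
is purely large. By the Elliott--Kucerovsky theorem (\cite{EK}; see \cite[Section 2]{Gab}), an extension of a nuclear algebra by a stable ideal whose unitisation is purely large is absorbing.

By (a), both boundary maps of the extension vanish and $\operatorname{Ext}_{\mathbb Z}(K_*(Q),K_*(B))=0$. The UCT shows that its class in $KK^1(Q,B)$ is zero. Being absorbing, it splits. Thus $Q$ embeds into $\cU$ and is quasidiagonal.
\end{proof}

\begin{theorem}\label{series}
Let $A$ be a unital C$^*$-algebra with a spectral triple of spectral dimension less than $n+1$. Then there are ideals $A=J_0\supseteq\dots\supseteq J_{n+1}=0$ such that each $J_i/J_{i+1}$ is stably finite. If $A$ is nuclear and its ideals satisfy the UCT, then each $J_i/J_{i+1}$ is quasidiagonal.
\end{theorem}
\begin{proof}
Apply Proposition \ref{chain}. Quotients of $\cM$ have stable rank one, so their subalgebras are stably finite. Under the additional hypotheses every subquotient of $A$ is nuclear, and it satisfies the UCT by the two-out-of-three property. So Proposition \ref{tww} applies.
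\end{proof}

\subsection{Passing to irreducible representations.}
A cutoff cannot simply be restricted to the fibres of a direct integral. Below dimension one, however, its commutators are small in trace norm, and such estimates do disintegrate.

\begin{lemma}\label{cut}
Let $S\ge0$ have rank at most $d\ge2$, let $F$ be a finite set of bounded operators and let $\delta>0$. There is $t\in[\delta,2\delta]$ such that $P=\chi_{(t,\infty)}(S)$ satisfies
\[
\sum_{b\in F}\|[P,b]\|\le C\delta^{-1}\log d\,\sum_{b\in F}\|[S,b]\|_1 ,
\]
where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
Let $\Omega$ consist of the $t\in[\delta,2\delta]$ at distance at least $\delta/4d$ from the spectrum of $S$. Then $|\Omega|\ge\delta/2$, and $\int_\Omega|\lambda-t|^{-1}dt\le1+2\log4d$ for every $\lambda$ in the spectrum. For $t\in\Omega$ put $Y=|S-t|$. The corner $c=Pb(1-P)$ satisfies $Yc+cY=P[S,b](1-P)$, so
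\[
c=\int_0^\infty e^{-uY}P[S,b](1-P)e^{-uY}\,du .
\]
If $[S,b]=\sum_i\mu_i|\xi_i\rangle\langle\eta_i|$ is a singular value decomposition, it follows that
\[
\|c\|\le\tfrac14\sum_i\mu_i\bigl(\langle Y^{-1}\xi_i,\xi_i\rangle+\langle Y^{-1}\eta_i,\eta_i\rangle\bigr).
\]
The same bound holds for $(1-P)bP$. Sum over $b$ and average over $t\in\Omega$.
\end{proof}

\begin{lemma}\label{fibre}
Let $A\subseteq B(H)$ have a $p$-cutoff, and let $J$ be an ideal with $TJ\subseteq\cI_\alpha$, $\alpha<1$. If the identity representation is written as $\int^\oplus\sigma_x\,d\mu(x)$, then $\sigma_x(J)$ is a quasidiagonal set of operators for almost every $x$.
\end{lemma}
\begin{proof}
We may assume $\alpha>0$. First we show that every finite subset of $J$ can be approximated by a finite set $F\subseteq\Alg_T$ with the following property: there are a projection $z\in B(H)$ and a positive $e\in J$ with $ez=z$ and $b=zbz$ for $b\in F$.

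Take a positive contraction $u\in J$ which is almost a unit for the given set. Take $v=v^*\in\Alg_T$ with $\|u-v\|<\eta$, for small $\eta$. Continuous functions of $v$ which vanish on $[-\eta,\eta]$ lie in $J$. Let $g$ be smooth, zero on $(-\infty,2\eta]$, with $\|g(v)-u\|\le5\eta$. We let $F$ consist of elements $g(v)b'g(v)$ with $b'\in\Alg_T$ close to the given elements. We take $z=\chi_{[2\eta,\infty)}(v)$, and for $e$ a suitable function of $v$. By separability it now suffices to prove that $\sigma_x(F)$ is almost surely a quasidiagonal set, for each such $F$.

Let $f\colon\R\to[0,1]$ be smooth, zero on $(-\infty,1/2]$ and one on $[1,\infty)$. Then $f(zT_kz)\to z$ strongly, and $\rank f(zT_kz)\le\rk_{1/2}(eT_k)$. Choose projections $z_k\le1-z$ of rank at most $R_k^\alpha$ converging strongly to $1-z$, and put $S_k=f(zT_kz)+z_k$. These are positive contractions converging strongly to $1$. Along a subsequence, which we choose with $R_k\ge2^k$, we have $\rank S_k=O(R_k^\alpha)$. For $b\in F$ we have $\|[S_k,b]\|=O(R_k^{-1})$ by \eqref{comm}, and so
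\begin{equation}\label{trace}
\|[S_k,b]\|_1=O(R_k^{\alpha-1}).
\end{equation}

For a finite rank operator $y=\sum|\xi_i\rangle\langle\eta_i|$ on $H$ put $y(x)=\sum|\xi_i(x)\rangle\langle\eta_i(x)|$. This is well defined almost everywhere, preserves positivity and does not increase rank. Moreover
\[
\int\|y(x)\|_1\,d\mu(x)\le\|y\|_1,\qquad[y,b](x)=[y(x),\sigma_x(b)].
\]
By \eqref{trace}, $\sum_k\log R_k\,\|[S_k(x),\sigma_x(b)]\|_1<\infty$ for almost all $x$. Choose unit vectors $\xi_j\in H$ such that the $\xi_j(x)$ are total in almost every fibre. Along a further subsequence, $(S_k\xi_j)(x)\to\xi_j(x)$ for all $j$ and almost all $x$.

Fix such an $x$ and $\delta>0$. Lemma \ref{cut} gives finite rank projections $P_k=\chi_{(t_k,\infty)}(S_k(x))$, with $t_k\le2\delta$, which asymptotically commute with $\sigma_x(F)$. The inequality $S_k\ge|S_k\xi_j\rangle\langle S_k\xi_j|$ passes to the fibre and gives $\|(1-P_k)(S_k\xi_j)(x)\|^2\le2\delta$. So $\limsup_k\|(1-P_k)\xi_j(x)\|^2\le2\delta$ for every $j$. As $\delta$ is arbitrary, $\sigma_x(F)$ is a quasidiagonal set.
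\end{proof}

\begin{theorem}\label{main}
Let $A$ be a unital nuclear C$^*$-algebra all of whose ideals satisfy the UCT. Then
\[
s(A)=\lin(A)\in\{0,1,2,\dots,\infty\}.
\]
If this number is finite, it is the spectral dimension of a spectral metric space on $A$.
\end{theorem}
\begin{proof}
By Theorem \ref{existence} it suffices to show that a spectral triple with $s_0(D)<p<n+1$ forces $\lin(A)\le n$. Write its representation as a direct integral $\int^\oplus\sigma_x\,d\mu(x)$ of irreducible representations \cite[8.5.2]{Dix}. For a set $Z$ of positive measure let $\pi_Z=\int_Z^\oplus\sigma_x\,d\mu(x)$. Then $\|\pi_Z(a)\|$ is the essential supremum of $\|\sigma_x(a)\|$ on $Z$.

Let $(a_j)$ be dense in $A$. Let $\mathcal Z$ be the countable family of sets defined by finitely many conditions $u_j<\|\sigma_x(a_j)\|<v_j$ with $u_j,v_j$ rational. Outside a null set, every $Z\in\mathcal Z$ containing $x$ has positive measure, and $\sigma_x$ factors through $\pi_Z(A)$. For such $x$, choose a decreasing sequence $Z_k\in\mathcal Z$ containing $x$, on which the first $k$ norms vary by at most $1/k$. Then $\|\pi_{Z_k}(a)\|$ decreases to $\|\sigma_x(a)\|$ for every $a\in A$. In other words,
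\begin{equation}\label{limit}
\sigma_x(A)=\varinjlim\pi_{Z_k}(A).
\end{equation}

Each $\pi_Z(A)$ has a $p$-cutoff. The ideals $J_i$ given by Proposition \ref{chain} have quasidiagonal subquotients by Proposition \ref{tww}, so $\pi_Z(A)^{(n)}\subseteq J_n$. By Lemma \ref{fibre}, the image of $\pi_Z(A)^{(n)}$ under $\sigma_x$ is a quasidiagonal set for almost every $x\in Z$.

As $\mathcal Z$ is countable, \eqref{limit} and Lemma \ref{derived}(3) show that, for almost every $x$, the algebra $\sigma_x(A)^{(n)}$ is the closure of an increasing union of quasidiagonal sets. It is therefore a quasidiagonal set, and $\ell(\sigma_x)\le n$. These representations separate the points of $A$ because their direct integral is faithful.
\end{proof}

\begin{theorem}\label{prime}
Let $A$ be a unital prime nuclear C$^*$-algebra all of whose ideals satisfy the UCT. The following are equivalent.
\begin{enumerate}
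\item $A$ has a finitely summable spectral triple.
\item $A$ carries a finitely summable spectral metric space.
\item $A$ has a finite composition series with quasidiagonal subquotients.
\item $A$ embeds into $\Toe^{\otimes n}\otimes B$ for some $n$ and some quasidiagonal $B$.
\end{enumerate}
The least $n$ in \textup{(4)} is $\ell(A)$, and $\ell(A)\le s(A)\le\ell(A)+1$. If $A$ has no ideal isomorphic to $\K$, then $s(A)=\ell(A)$.
\end{theorem}
\begin{proof}
Being prime and separable, $A$ has a faithful irreducible representation $\sigma$, and $\lin(A)\le\ell(\sigma)$. If $\sigma(A)\supseteq\K$, every separating family of irreducible representations contains one equivalent to $\sigma$. Otherwise $\ell(\sigma)=\ell(A)\le\lin(A)$. In both cases Theorem \ref{main} gives
\begin{equation}\label{primeformula}
s(A)=\ell(\sigma).
\end{equation}
The assertions now follow from Lemma \ref{derived}, Corollary \ref{embed} and Theorem \ref{existence}.
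\end{proof}

\section{Examples}\label{eg}

\subsection{Extensions.}
The problem underlying \cite{HZ} is whether spectral triples on an ideal and its quotient yield one on the extension. For prime algebras no compatibility between the two triples is needed, and neither of them has to satisfy the metric condition.

\begin{corollary}
Let $E$ be as in Theorem \ref{prime}, and let $I$ be a non-zero proper ideal. If $\widetilde I$ and $E/I$ have spectral triples of finite dimensions $p$ and $r$, then $E$ carries a spectral metric space of dimension at most $\lfloor p\rfloor+\lfloor r\rfloor+1$.
\end{corollary}
\begin{proof}
Represent $E$ faithfully and irreducibly. Then $\widetilde I=I+\C1$ acts irreducibly too, so $\widetilde I^{(\lfloor p\rfloor)}$ is a quasidiagonal set by \eqref{primeformula}. By Theorem \ref{series}, $E^{(\lfloor r\rfloor+1)}\subseteq I$. Hence $E^{(\lfloor p\rfloor+\lfloor r\rfloor+1)}\subseteq\widetilde I^{(\lfloor p\rfloor)}$, and Theorem \ref{existence} applies.
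\end{proof}

The bound is sharp, since $s(\widetilde\K)=s(C(\T))=0$ and $s(\Toe)=1$. Primeness cannot be dropped.

\begin{example}
The unitised cone $C$ over $\mathcal O_2$ is quasidiagonal \cite{Voi3}. Apart from one character, its irreducible representations have image $\mathcal O_2$, so $s(C)=\infty$. Thus the triples of \cite{SZ} cannot always be made finitely summable.

Now represent $C$ faithfully with infinite multiplicity and put $A=C+\K$. Then $s(A)=0$, and $A$ maps onto $\mathcal O_2$. Let $0\to\K\to E\to A\to0$ be the pull-back of the Cuntz--Toeplitz extension of $\mathcal O_2$. The irreducible representation of $E$ which does not vanish on this ideal $\K$ has properly infinite image, so it has infinite length. Hence $s(E)=\infty$.
\end{example}

\begin{example}
Let $E\subseteq B(H)$ be the essential unital extension of $C(\R P^2)$ by $\K$ representing the non-zero element of $\operatorname{Ext}(\R P^2)=\mathbb Z/2$. Twice this extension is trivial, so $E$ is a quasidiagonal algebra. It is not a quasidiagonal set of operators, because quasidiagonal extensions over a finite complex are trivial \cite{Br}. So $\ell(E)=0$ and $s(E)=1$, and both values allowed by Theorem \ref{prime} occur.
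\end{example}

\subsection{Noncommutative spheres.}
Let $0<q<1$. We write $C(S_q^m)$ for the quantum spheres of \cite{HS}. Thus $S_q^2$ is the equatorial Podle\'s sphere and $S_q^3=SU_q(2)$.

\begin{theorem}
For $m\ge2$, every spectral triple on $C(S_q^m)$ has spectral dimension at least $\lfloor m/2\rfloor$. This value is attained by a spectral metric space.
\end{theorem}
\begin{proof}
Put $A=C(S_q^m)$ and $n=\lfloor m/2\rfloor$. By \cite{HS}, for odd $m$ the algebra $A$ is the C$^*$-algebra of the graph with vertices $v_0,\dots,v_n$ and one edge from $v_i$ to $v_j$ whenever $i\le j$. For even $m$, the vertex $v_n$ and its loop are replaced by two sinks. Let $p_i$ be the projection of $v_i$, where $p_n$ is the sum of the two sink projections in the even case. Let $I_i$ be the ideal generated by $p_i$. Then $A=I_0\supseteq\dots\supseteq I_n$, and $I_i/I_{i+1}$ is stably isomorphic to $C(\T)$. The ideal $I_n$ is essential and isomorphic to $\K\otimes C(\T)$ or $\K\oplus\K$. In particular $A$ is of type I.

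For $i<n$, the loop at $v_i$ makes $p_i$ equivalent to a subprojection whose complement in $p_i$ generates $I_{i+1}$. So every stably finite quotient of $I_i$ annihilates $I_{i+1}$, and $A^{(i)}=I_i$. If an irreducible representation $\sigma$ does not vanish on $I_n$, Lemma \ref{derived} gives $\sigma(A)^{(n)}=\sigma(I_n)=\K$. Hence $\ell(\sigma)=n$. These representations separate points, and every separating family contains one of them. So $\lin(A)=n$.
\end{proof}

The one-dimensional triple on $C(S_q^2)$ in \cite{HZ} therefore has the least possible dimension. On $C(SU_q(2))$, where \cite{HZ} gives dimension two, the least dimension is one. Every positive integer occurs as $s(A)$ for a type I algebra. The unitisation of $\bigoplus_mC(S_q^m)$ is a type I algebra with no finitely summable spectral triple, although each of its non-zero quotients has a tracial state.

\section{Outlook}

\noindent
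1. We have not removed the UCT from the lower bound. Without it we obtain stably finite subquotients, so a positive answer to Blackadar and Kirchberg's question whether stably finite nuclear algebras are quasidiagonal would suffice. Less may be needed.

\begin{question}
Is $s(A)=\lin(A)$ for every unital nuclear C$^*$-algebra?
\end{question}

\noindent
2. Prescribing the K-homology class of the triple can raise the dimension, as the fundamental class of a manifold shows.

\begin{question}
What is the least spectral dimension of a spectral metric space representing a given class in $K^*(A)$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Bla} B.~Blackadar. \emph{$K$-theory for operator algebras}. Second edition, Cambridge University Press, 1998.

\bibitem{Bla2} B.~Blackadar. \emph{Operator algebras}. Encyclopaedia of Mathematical Sciences 122, Springer, 2006.

\bibitem{BK1} B.~Blackadar and E.~Kirchberg. Inner quasidiagonality and strong NF algebras. \emph{Pacific J. Math.}, 198:307--329, 2001.

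\bibitem{BK2} B.~Blackadar and E.~Kirchberg. Irreducible representations of inner quasidiagonal $C^*$-algebras. \emph{Canad. Math. Bull.}, 54:385--395, 2011.

\bibitem{Br} L.~G. Brown. The universal coefficient theorem for Ext and quasidiagonality. In \emph{Operator algebras and group representations}, pages 60--64. Pitman, 1984.

\bibitem{BO} N.~P. Brown and N.~Ozawa. \emph{$C^*$-algebras and finite-dimensional approximations}. American Mathematical Society, 2008.

\bibitem{CI1} E.~Christensen and C.~Ivan. Spectral triples for AF $C^*$-algebras and metrics on the Cantor set. \emph{J. Operator Theory}, 56:17--46, 2006.

\bibitem{CI2} E.~Christensen and C.~Ivan. Sums of two-dimensional spectral triples. \emph{Math. Scand.}, 100:35--60, 2007.

\bibitem{CI3} E.~Christensen and C.~Ivan. Extensions and degenerations of spectral triples. \emph{Comm. Math. Phys.}, 285:925--955, 2009.

\bibitem{Con} A.~Connes. Compact metric spaces, Fredholm modules, and hyperfiniteness. \emph{Ergodic Theory Dynam. Systems}, 9:207--220, 1989.

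\bibitem{DGL} R.~J. Deeley, M.~Goffeng and L.~Lorenzo. Finite-summability in the noncommutative geometry of crossed products. arXiv:2611.19583, 2026.

\bibitem{Dix} J.~Dixmier. \emph{$C^*$-algebras}. North-Holland, 1977.

\bibitem{EK} G.~A. Elliott and D.~Kucerovsky. An abstract Voiculescu--Brown--Douglas--Fillmore absorption theorem. \emph{Pacific J. Math.}, 198:385--409, 2001.

\bibitem{Gab} J.~Gabe. A note on nonunital absorbing extensions. \emph{Pacific J. Math.}, 284:383--393, 2016.

\bibitem{HZ} A.~Hawkins and J.~Zacharias. Spectral metric spaces on extensions of $C^*$-algebras. \emph{Comm. Math. Phys.}, 350:475--506, 2017. arXiv:1511.00454.

\bibitem{HjR} J.~Hjelmborg and M.~R{\o}rdam. On stability of $C^*$-algebras. \emph{J. Funct. Anal.}, 155:153--170, 1998.

\bibitem{HS} J.~H. Hong and W.~Szyma\'nski. Quantum spheres and projective spaces as graph algebras. \emph{Comm. Math. Phys.}, 232:157--188, 2002.

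\bibitem{Kas} G.~G. Kasparov. Hilbert $C^*$-modules: theorems of Stinespring and Voiculescu. \emph{J. Operator Theory}, 4:133--150, 1980.

\bibitem{Ri} M.~A. Rieffel. Metrics on states from actions of compact groups. \emph{Doc. Math.}, 3:215--229, 1998.

\bibitem{RS} J.~Rosenberg and C.~Schochet. The K\"unneth theorem and the universal coefficient theorem for Kasparov's generalized $K$-functor. \emph{Duke Math. J.}, 55:431--474, 1987.

\bibitem{Sch1} C.~Schafhauser. A new proof of the Tikuisis--White--Winter theorem. \emph{J. Reine Angew. Math.}, 759:291--304, 2020.

\bibitem{Sch2} C.~Schafhauser. Subalgebras of simple AF-algebras. \emph{Ann. of Math.}, 192:309--352, 2020.

\bibitem{SZ} A.~Skalski and J.~Zacharias. A note on spectral triples and quasidiagonality. \emph{Expo. Math.}, 27:137--141, 2009.

\bibitem{Tho} K.~Thomsen. On absorbing extensions. \emph{Proc. Amer. Math. Soc.}, 129:1409--1417, 2001.

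\bibitem{TWW} A.~Tikuisis, S.~White and W.~Winter. Quasidiagonality of nuclear $C^*$-algebras. \emph{Ann. of Math.}, 185:229--284, 2017.

\bibitem{Voi1} D.~Voiculescu. A non-commutative Weyl--von Neumann theorem. \emph{Rev. Roumaine Math. Pures Appl.}, 21:97--113, 1976.

\bibitem{Voi2} D.~Voiculescu. On the existence of quasicentral approximate units relative to normed ideals. Part I. \emph{J. Funct. Anal.}, 91:1--36, 1990.

\bibitem{Voi3} D.~Voiculescu. A note on quasi-diagonal $C^*$-algebras and homotopy. \emph{Duke Math. J.}, 62:267--271, 1991.

\end{thebibliography}

\end{document}
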